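\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vp}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Glimm's scheme with arbitrary bounded data]{Convergence of Glimm's scheme for isentropic gas flow with arbitrary bounded data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Convergence proofs for Glimm's random choice scheme rest on bounds for the total variation. For isentropic gas dynamics with $\gamma>1$ such bounds are available only under restrictions on the data. Chen and Jenssen showed that the tool which removes these restrictions for isothermal flow, a scalar field with non-increasing variation, does not exist when $\gamma>1$.

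We show that the scheme converges nonetheless. For Glimm's original scheme, which draws an independent sample in each mesh cell, we prove almost sure convergence, up to subsequences, to an entropy solution. This holds for every $\gamma>1$ and all bounded measurable data, vacuum included.

The proof uses two facts which we establish for arbitrary systems in one space dimension, assuming only that the approximations stay bounded. The mean square jump between adjacent cells is $O(1/|\log h|)$, where $h$ is the mesh size. Moreover, the limiting Young measures are measure-valued solutions satisfying Tartar's commutation relation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study the Cauchy problem for isentropic gas flow in one space dimension, written in Eulerian coordinates so that vacuum is allowed:
\begin{align}
\rho_t+(\rho u)_x&=0,\label{mass}\\
(\rho u)_t+(\rho u^2+\rho^\gamma)_x&=0,\qquad \gamma>1.\label{mom}
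\end{align}
The initial density $\rho_0\geq0$ and velocity $u_0$ are bounded and measurable. Nothing is assumed about their size or their variation.

Glimm's scheme \cite{gl} approximates a solution by solving Riemann problems exactly for one time step and then sampling the result at random points. The convergence proof uses a bound on the total variation twice: to obtain compactness, and to show that the sampling errors cancel. The second use is needed because the scheme is not conservative. Even a strong limit of the approximations is not evidently a weak solution.

Glimm proved the required bound for data of small variation, and Glimm and Lax \cite{gll} treated data of small oscillation. For $\gamma=1$, Nishida \cite{ni} allowed any BV data away from vacuum; see Bakhvalov \cite{ba} and Temple \cite{te} for other special systems. For $\gamma>1$, the results of Nishida and Smoller \cite{ns} and DiPerna \cite{dp73} apply when $\gamma-1$ times the initial variation is small.

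There are known obstacles to going further along this route. Chen and Jenssen \cite{cj} proved that for $\gamma>1$ no non-degenerate $C^2$ function of the state has non-increasing variation across all the interactions of the Glimm scheme. Bressan, Chen and Zhang \cite{bcz} then built front tracking approximations, with exact wave strengths but inexact speeds, whose variation grows without bound; see also \cite{bczz} and the survey \cite{br}.

Entropy solutions for arbitrary bounded data do exist. They are obtained by the compensated compactness method of Tartar and Murat \cite{ta,mu}, as limits of viscous approximations or of the Lax--Friedrichs and Godunov schemes \cite{dp83a,dp83b,ch,dcl,lpt,lps}. Those proofs rely on the dissipation which viscosity or cell averaging supplies. Sampling supplies none, since it preserves the expectation of every entropy. We know of no earlier convergence proof for the Glimm scheme for \eqref{mass}--\eqref{mom} with general large data, even in BV.

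In this paper we give one. Throughout, ``the Glimm scheme'' means the scheme of \cite{gl}, with an independent sample in each cell. Stated informally, our results are as follows.
\begin{itemize}
\item[I.] A substitute for the variation bound: for any system, as long as the approximations stay bounded, the mean square jump between adjacent cells is $O(1/|\log h|)$; see Theorem \ref{log_thm}.
\item[II.] Consistency and compensated compactness: under the same condition, almost surely, every limiting Young measure is a measure-valued entropy solution and satisfies Tartar's commutation relation; see Theorem \ref{cc_thm}.
\item[III.] Convergence: for \eqref{mass}--\eqref{mom}, with any $\gamma>1$ and any bounded data, the approximations are almost surely precompact in $L^1_{\rm loc}$, and all their limits are entropy solutions; see Theorem \ref{main}.
\end{itemize}

The idea behind I is that the sampling errors are uncorrelated, and at the same time form the discrete divergence of a bounded vector field in the $(t,x)$-plane. White noise in two dimensions just fails to lie in $H^{-1}$, so the two properties force the errors to be small. The resulting estimate is too weak to give the $H^{-1}$ compactness required by the div--curl lemma. We therefore prove II directly, using a quadratic interaction functional in which the sampling errors appear only through martingales. Part III then follows from the known reduction theorem for Young measures.

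\section{The Glimm scheme for general systems}\label{setup}
\subsection{Systems and assumptions}
We work with a system
\begin{equation}\label{claw}
U_t+f(U)_x=0,\qquad U(t,x)\in\RR^d.
\end{equation}
Let $K\subset K'\subset\RR^d$ be compact sets and let $f$ be continuous on $K'$. Fix a speed bound $\Lambda>0$ and a mesh ratio $\mu>0$ with $\mu\Lambda<1$. A \emph{Riemann solver} is a Borel map $R:\RR\times K\times K\to K'$ such that
\begin{equation}\label{A1}
R(\xi;U_l,U_r)=U_l\ \text{ for }\xi<-\Lambda,\qquad R(\xi;U_l,U_r)=U_r\ \text{ for }\xi>\Lambda,
\end{equation}
and
\begin{equation}\label{A2}
\frac12\int_{-1}^1R(\theta/\mu;U_l,U_r)\,d\theta=\frac{U_l+U_r}2-\frac\mu2\big(f(U_r)-f(U_l)\big).
\end{equation}
If $R(x/t;U_l,U_r)$ is a weak solution of \eqref{claw} satisfying \eqref{A1}, then \eqref{A2} follows by integrating over $(0,\mu)\times(-1,1)$. Conservative approximate solvers, as in Harten and Lax \cite{hl}, are also allowed. We assume neither strict hyperbolicity nor genuine nonlinearity.

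\subsection{The scheme}
For $0<h\leq\frac12$ put $x_j=jh$ and $t_n=n\mu h$. A \emph{node} is a pair of integers $(n,j)$ with $n\geq0$ and $n+j$ even. Sums over a spatial index run over the nodes of the row in question. Let $\theta^n_j$ be independent random variables, one for each node with $n\geq1$, uniformly distributed on $[-1,1]$. Starting from non-random values $U^0_j\in K$, set
\begin{equation}\label{scheme}
U^{n+1}_j=R\big(\theta^{n+1}_j/\mu;\,U^n_{j-1},U^n_{j+1}\big).
\end{equation}
Let $n_*\leq\infty$ be the first row which contains a value outside $K$. Then $U^n_j\in K'$ is defined for $n\leq n_*$. If $K$ is an invariant region, that is, if $K'=K$, then $n_*=\infty$. The approximate solution is
\[U^h(t,x)=U^n_j\qquad\text{for } t_n\leq t<t_{n+1},\quad x_{j-1}\leq x<x_{j+1}.\]

We write $\cF_n$ for the $\sigma$-algebra generated by the samples in rows $1,\dots,n$. Note that $\{n<n_*\}\in\cF_n$. We also order the nodes row by row, and from left to right within a row. Random variables $c^n_j$ are called \emph{predictable} if each is a measurable function of the samples at the nodes strictly preceding $(n,j)$.

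\subsection{Dissipative pairs}
By a \emph{pair} we mean two real functions $(\eta,q)$ on $K'$, with $\eta$ Lipschitz and $q$ continuous. Its dissipation in a Riemann problem is
\begin{equation}\label{D}
D_\eta(U_l,U_r):=\frac{\eta(U_l)+\eta(U_r)}2-\frac\mu2\big(q(U_r)-q(U_l)\big)-\frac12\int_{-1}^1\eta\big(R(\theta/\mu;U_l,U_r)\big)\,d\theta.
\end{equation}

\begin{definition}
The pair $(\eta,q)$ is \emph{dissipative} if $D_\eta\geq0$ on $K\times K$.
\end{definition}

By \eqref{A2}, each component of $\pm(U,f(U))$ is a dissipative pair. Suppose that $\nabla q=\nabla\eta\,Df$, and that $R$ is an exact solution made up of finitely many shocks and centered rarefactions. Then the divergence theorem gives
\begin{equation}\label{D_shocks}
D_\eta=\frac\mu2\sum_{\text{shocks}}\big(\sigma[\eta]-[q]\big),
\end{equation}
where $\sigma$ is the shock speed and $[\,\cdot\,]$ is the right value minus the left value. The sign of each term can be read off from a classical computation of Lax (see \cite{daf}). Write
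\[\eta(U|S):=\eta(U)-\eta(S)-\nabla\eta(S)(U-S).\]

\begin{lemma}\label{lax}
Let $S(z)$ and $\sigma(z)$, $0\leq z\leq1$, be $C^1$ and satisfy $S(0)=U_-$, $f(S)-f(U_-)=\sigma(S-U_-)$ and $\sigma'\leq0$. Suppose that $f,\eta,q$ are $C^1$ near the arc $S$, with $\nabla q=\nabla\eta\,Df$, and that $\eta(U_-|S(z))\geq0$ for all $z$. Then $\sigma[\eta]-[q]\geq0$ for the shock with left state $U_-$ and right state $S(1)$.
\end{lemma}
\begin{proof}
Differentiating the Rankine--Hugoniot relation gives $(Df(S)-\sigma)S'=\sigma'(S-U_-)$. Hence
\[\frac d{dz}\Big\{\sigma\big(\eta(S)-\eta(U_-)\big)-q(S)+q(U_-)\Big\}=-\sigma'\,\eta(U_-|S)\geq0.\qedhere\]
\end{proof}

\subsection{Sampling errors}
For a pair $(\eta,q)$ and $n<n_*$, define
\[e^{n+1}_j(\eta):=\eta(U^{n+1}_j)-\frac12\int_{-1}^1\eta\big(R(\theta/\mu;U^n_{j-1},U^n_{j+1})\big)\,d\theta,\]
and put $e^{n+1}_j(\eta):=0$ for $n\geq n_*$. The vector obtained by taking for $\eta$ the components of $U$ is denoted $E^{n+1}_j$. Each error has conditional mean zero given the samples at the preceding nodes. In particular, as Glimm observed, errors at distinct nodes are orthogonal. By \eqref{A2},
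\begin{equation}\label{LF}
U^{n+1}_j=\frac{U^n_{j-1}+U^n_{j+1}}2-\frac\mu2\big(f(U^n_{j+1})-f(U^n_{j-1})\big)+E^{n+1}_j\qquad(n<n_*).
\end{equation}
So the Glimm scheme is the Lax--Friedrichs scheme perturbed by martingale differences.

Set $v^{n+1}_j:=\EE\big[\,|E^{n+1}_j|^2\,\big|\,\cF_n\big]$. The variance of a random vector $X$ equals $\frac12\EE|X-X'|^2$, where $X'$ is an independent copy. This has two consequences. First,
\begin{equation}\label{var_eta}
\EE\big[e^{n+1}_j(\eta)^2\,\big|\,\cF_n\big]\leq\operatorname{Lip}(\eta)^2\,v^{n+1}_j.
\end{equation}
Second, by \eqref{A1} the sample falls to the left of all waves with probability at least $\beta:=(1-\mu\Lambda)/2$, and likewise to the right. Therefore
\begin{equation}\label{var_jump}
\beta^2\,|U^n_{j+1}-U^n_{j-1}|^2\leq v^{n+1}_j\qquad(n<n_*).
\end{equation}

\section{A logarithmic bound on the sampling errors}
For $T,L>0$ let $N$ be the largest integer with $t_N\leq T$, and put
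\[V_h=V_h(T,L):=h^2\sum_{n=1}^N\ \sum_{|x_j|\leq L}v^n_j.\]
The sum has $O(h^{-2})$ bounded terms, so $V_h$ is bounded. By \eqref{var_jump} it controls the mean square jump between adjacent cells.

\begin{theorem}\label{log_thm}
There is a constant $C$, depending only on $T$, $L$, $\mu$ and $\max_{K'}(|U|+|f(U)|)$, such that for all $0<h\leq\frac12$ and all initial values in $K$,
\[\EE V_h\leq\frac C{|\log h|}\qquad\text{and}\qquad\EE V_h^2\leq\frac C{|\log h|^2}.\]
\end{theorem}

\begin{proof}
Fix $\psi\in C_c^\infty(\RR)$ with $\psi=1$ on $[-L,L]$, and write $\psi_j=\psi(x_j)$. Fix also a row $m$ with $0\leq m<N$. For $(\omega,\zeta)\in[-\pi,\pi]^2$ define
\[\hat E(\omega,\zeta):=\sum_{n=m}^{N-1}\sum_j\psi_j\,E^{n+1}_j\,\ee^{-\ii(n\omega+j\zeta)}.\]
We claim that, for every choice of the samples,
\begin{equation}\label{Hminus1}
\iint_{[-\pi,\pi]^2}\frac{|\hat E(\omega,\zeta)|^2}{h^2+\omega^2+\zeta^2}\,d\omega\,d\zeta\leq\frac C{h^2}.
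\end{equation}

Let $N'=\min(N,n_*)$. Only the terms with $n<N'$ contribute to $\hat E$, so we may assume $m<N'$. Put
\[X_n(\zeta)=\sum_j\psi_jU^n_j\ee^{-\ii j\zeta},\qquad Y_n(\zeta)=\sum_j\psi_jf(U^n_j)\ee^{-\ii j\zeta}.\]
Multiply \eqref{LF} by $\psi_j\ee^{-\ii j\zeta}$ and sum over $j$. This gives
\[\sum_j\psi_jE^{n+1}_j\ee^{-\ii j\zeta}=X_{n+1}-(\cos\zeta)X_n+\ii\mu(\sin\zeta)Y_n+Z_n\qquad(n<N'),\]
where $Z_n$ collects the terms containing $\psi_j-\psi_{j\pm1}=O(h)$. Each of $X_n,Y_n,Z_n$ has $O(1/h)$ non-zero Fourier coefficients. By Parseval's identity, in $L^2(-\pi,\pi)$,
\[\|X_n\|^2+\|Y_n\|^2\leq C/h,\qquad\|Z_n\|^2\leq Ch.\]
Let $\hat X=\sum_{n=m}^{N'-1}\ee^{-\ii n\omega}X_n$, and define $\hat Y$, $\hat Z$ likewise. Then
\begin{equation}\label{Ehat}
\hat E=(\ee^{\ii\omega}-\cos\zeta)\hat X+\ii\mu(\sin\zeta)\hat Y+\hat Z+\ee^{-\ii(N'-1)\omega}X_{N'}-\ee^{-\ii(m-1)\omega}X_m.
\end{equation}
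As $N'\leq C/h$, we have $\|\hat X\|^2+\|\hat Y\|^2\leq Ch^{-2}$ and $\|\hat Z\|^2\leq C$ in $L^2([-\pi,\pi]^2)$. Each term of \eqref{Ehat} now contributes at most $Ch^{-2}$ to \eqref{Hminus1}:
\begin{itemize}
\item the first two, because $|\ee^{\ii\omega}-\cos\zeta|^2+\sin^2\zeta\leq C(\omega^2+\zeta^2)$;
\item the third, because the weight is at most $h^{-2}$;
\item the last two, because $\int(h^2+\omega^2)^{-1}d\omega\leq\pi/h$ and $\|X_n\|^2\leq C/h$.
\end{itemize}
This proves \eqref{Hminus1}.

The errors in rows after $m$ are orthogonal conditionally on $\cF_m$. Hence, for every $(\omega,\zeta)$,
\[\EE\big[\,|\hat E(\omega,\zeta)|^2\,\big|\,\cF_m\big]=\EE\Big[\sum_{n=m}^{N-1}\sum_j\psi_j^2\,v^{n+1}_j\,\Big|\,\cF_m\Big].\]
The right side does not depend on $(\omega,\zeta)$. The integral of the weight in \eqref{Hminus1} over the unit disk is $\pi\log(1+h^{-2})\geq2\pi|\log h|$. With $w_n:=h^2\sum_{|x_j|\leq L}v^{n+1}_j$ we conclude that
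\begin{equation}\label{cond}
\EE\Big[\sum_{n=m}^{N-1}w_n\,\Big|\,\cF_m\Big]\leq\delta:=\frac C{|\log h|}\qquad(0\leq m<N).
\end{equation}
The case $m=0$ is the first assertion. For the second, note that $w_m$ is $\cF_m$-measurable and that $V_h^2\leq2\sum_mw_m\sum_{n\geq m}w_n$. So \eqref{cond} gives $\EE V_h^2\leq2\delta\,\EE V_h\leq2\delta^2$.
\end{proof}

From now on we fix a sequence of mesh sizes $h_k\leq\frac12$ with
\begin{equation}\label{mesh}
\sum_k|\log h_k|^{-2}<\infty,
\end{equation}
for instance $h_k=2^{-k}$. The same array of samples may be used for all $k$. By Theorem \ref{log_thm} we have $\sum_k\EE V_{h_k}^2<\infty$, so $V_{h_k}\to0$ almost surely.

\begin{lemma}\label{noise}
Let $\eta$ be Lipschitz on $K'$. For each $h$ let $c^n_j$ be predictable, bounded by a constant independent of $h$, and zero unless $t_n\leq T$ and $|x_j|\leq L$. Then, almost surely,
\[M_h:=\max_m\Big|\,h\sum_{n=1}^m\sum_jc^n_j\,e^n_j(\eta)\Big|\longrightarrow0\qquad\text{along }h=h_k.\]
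\end{lemma}
\begin{proof}
Taken in the order of the nodes, the finitely many terms $hc^n_je^n_j(\eta)$ are martingale differences $d_i$, with $|d_i|\leq Ch$. Let $s^2$ be the sum of their conditional variances. The law of $e^n_j(\eta)$ given the preceding samples is its law given $\cF_{n-1}$, so $s^2\leq CV_h$ by \eqref{var_eta}. The Burkholder--Rosenthal inequality \cite[Theorem 21.1]{bu} states that
\[\EE\max_l\Big|\sum_{i\leq l}d_i\Big|^4\leq C\Big(\EE s^4+\sum_i\EE d_i^4\Big).\]
Therefore $\EE M_h^4\leq C(\EE V_h^2+h^2\,\EE V_h)\leq C|\log h|^{-2}$. This is summable along $h_k$.
\end{proof}

\section{Compensated compactness for the Glimm scheme}
Let $U_0:\RR\to K$ be measurable, and assume that $U^{h_k}(0,\cdot)\to U_0$ in $L^1_{\rm loc}(\RR)$. Recall that any sequence of $K$-valued measurable functions has a subsequence which generates a Young measure $\nu_{t,x}$. This means that, for every continuous $g$, the compositions with $g$ converge weak-$*$ to
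\[\av g(t,x):=\int_Kg\,d\nu_{t,x}.\]
The subsequence converges in $L^1_{\rm loc}$ if $\nu_{t,x}$ is a Dirac mass for almost every $(t,x)$; see \cite{ta,daf}.

\begin{theorem}\label{cc_thm}
Assume \eqref{A1}, \eqref{A2} and \eqref{mesh}. With probability one the following holds. Let $0<T\leq\infty$, and take any subsequence of $(U^{h_k})$ which has values in $K$ on $[0,T)\times\RR$ and generates a Young measure there. Then:
\begin{itemize}
\item[(a)] for every dissipative pair $(\eta,q)$ and every non-negative $\vp\in C_c^\infty((-\infty,T)\times\RR)$,
\begin{equation}\label{mv}
\int_0^T\!\!\int_\RR\av\eta\vp_t+\av q\vp_x\,dx\,dt+\int_\RR\eta(U_0)\vp(0,x)\,dx\geq0;
\end{equation}
\item[(b)] for almost every $(t,x)\in(0,T)\times\RR$ and all dissipative pairs $(\eta,q)$, $(\tilde\eta,\tilde q)$,
\begin{equation}\label{tartar}
\av{\eta\tilde q-q\tilde\eta}=\av\eta\av{\tilde q}-\av q\av{\tilde\eta}.
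\end{equation}
\end{itemize}
\end{theorem}

Part (a), applied to the components of $\pm(U,f)$, shows that every strong limit is a weak solution with data $U_0$. By bilinearity, \eqref{tartar} extends to differences of dissipative pairs.

We first specify the exceptional set. Let $\cP$ be a countable set of dissipative pairs which is dense among all such pairs in the maximum norm on $K'$. Let $\cT$ be a countable set of non-negative functions in $C_c^\infty(\RR^2)$ with the following property: each non-negative $\vp\in C_c^\infty(\RR^2)$ is a $C^1$ limit of members of $\cT$ supported in any given neighborhood of its support. Both sets exist by separability. It suffices to prove \eqref{mv} and \eqref{tartar} for pairs in $\cP$ and test functions in $\cT$.

We discard a null set so that, along $h_k$, the quantities $V_h(T',L)$ tend to zero for all positive integers $T',L$, and the sums of sampling errors arising from \eqref{one_step} and \eqref{mart} below tend to zero in the sense of Lemma \ref{noise}. There are countably many of these sums, and their definition involves neither $T$ nor the subsequence. The rest of the argument is deterministic, and $h\to0$ refers to the chosen subsequence. It has two steps:
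\begin{itemize}
\item[] {\bf Step 1:} Testing the entropy balance against a smooth function gives (a), a bound on the total dissipation, and compactness in time of spatial averages.
\item[] {\bf Step 2:} The balance for a quadratic interaction functional gives (b).
\end{itemize}

\subsection{Step 1: The entropy balance}
Fix $(\eta,q)\in\cP$ and write
\[a^n_j=\eta(U^n_j),\qquad b^n_j=q(U^n_j),\qquad a^{n,\pm}_j=\tfrac12\big(a^n_j\pm\mu b^n_j\big).\]
Put also $a^h=\eta(U^h)$, $b^h=q(U^h)$, $e^n_j=e^n_j(\eta)$ and $D^{n+1}_j=D_\eta(U^n_{j-1},U^n_{j+1})\geq0$. For $n<n_*$, the definition \eqref{D} gives
\begin{equation}\label{balance}
a^n_j=a^{n,+}_j+a^{n,-}_j,\qquad a^{n+1}_j=a^{n,+}_{j-1}+a^{n,-}_{j+1}-D^{n+1}_j+e^{n+1}_j.
\end{equation}
Thus, in each step, the parts $a^{n,+}_j$ and $a^{n,-}_j$ move a distance $h$ to the right and to the left, respectively.

\begin{lemma}\label{step1}
Inequality \eqref{mv} holds. Furthermore:
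\begin{itemize}
\item[(i)] For $T'<T$ and $L>0$, the sum $h\sum_{0<t_n\leq T'}\sum_{|x_j|\leq L}D^n_j$ stays bounded as $h\to0$.
\item[(ii)] If $g^h\to g$ weak-$*$ in $L^\infty((0,T)\times\RR)$ and $G\in L^1((0,T)\times\RR^2)$, then
\[\iiint G(t,x,y)\,a^h(t,x)\,g^h(t,y)\,dx\,dy\,dt\longrightarrow\iiint G(t,x,y)\,\av\eta(t,x)\,g(t,y)\,dx\,dy\,dt.\]
\end{itemize}
\end{lemma}
\begin{proof}
Let $\vp\in\cT$ be supported in $\{t<T\}$. Put $\vp^n_j=\vp(t_n,x_j)$ and $I^n=2h\sum_j\vp^n_ja^n_j$. By \eqref{balance} and Taylor's formula,
\begin{equation}\label{one_step}
I^{n+1}-I^n=2\mu h^2\sum_j\big(a\vp_t+b\vp_x\big)^n_j+2h\sum_j\vp^{n+1}_j\big(e^{n+1}_j-D^{n+1}_j\big)+O(h^2).
\end{equation}
We sum over $n$, using Lemma \ref{noise} and the fact that a cell has area $2\mu h^2$. With $J^h(t)=\int a^h\vp\,dx$, the result is
\begin{equation}\label{J}
J^h(t)=J^h(0)+\int_0^t\!\!\int_\RR a^h\vp_t+b^h\vp_x\,dx\,dt'-2h\sum_{0<t_n\leq t}\sum_j\vp^n_jD^n_j+o(1),
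\end{equation}
uniformly for $t<T$. Taking $t$ beyond the support of $\vp$ gives \eqref{mv}. The identity also shows that the sum containing $D^n_j$ is bounded. Choosing $\vp\geq\frac12$ on $[0,T']\times[-L,L]$, we obtain (i).

By \eqref{J}, the function $J^h$ differs by a uniform $o(1)$ from a function whose variation in $t$ is bounded independently of $h$. By Helly's theorem, $J^h$ converges in $L^1(0,T)$ to its weak limit $\int\av\eta\vp\,dx$. This proves (ii) when $G=\vp(t,x)\vp_1(t,y)$ with $\vp_1$ continuous and compactly supported, because $\int g^h\vp_1\,dy$ converges weak-$*$ in $t$. Such products span a dense subspace of $L^1((0,T)\times\RR^2)$, and $a^h$, $g^h$ are uniformly bounded. Hence (ii) holds for all $G$.
\end{proof}

\subsection{Step 2: The interaction functional}
We use a localized lattice version of an interaction identity which goes back to Bony and Varadhan; see Golse and Perthame \cite{gp} for its use in conservation laws. What matters here is that the functional never couples a cell with itself. As a result, sampling does not change its conditional mean.

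Fix $(\eta,q),(\tilde\eta,\tilde q)\in\cP$, and mark with a tilde all quantities belonging to the second pair. Fix an even function $\chi\in C_c^\infty(-1,1)$ with $\chi=1$ near $0$. For $\vp\in\cT$ supported in $(0,T)\times\RR$, and $\ell\in\{1,\frac12,\frac13,\dots\}$, set
\[W(t,x,y)=\vp(t,x)\,\chi\Big(\frac{y-x}\ell\Big).\]
For functions $z,\tilde z$ on the nodes of row $n$ define, with $\sgn0=0$,
\[B_n[z,\tilde z]:=4h^2\sum_{i,j}\sgn(j-i)\,W(t_n,x_i,x_j)\,z_i\tilde z_j,\qquad Q^n:=B_n[a^n,\tilde a^n].\]
For small $h$ there is an $m$ such that $t_m<T$ and $\vp$ vanishes for $t\geq t_m$. Then $Q^0=Q^m=0$. We split the increment $Q^{n+1}-Q^n$ into three parts and sum each over $0\leq n<m$. We let $h\to0$ first, and then $\ell\to0$.

For a given $n$ write
\[z_j=a^{n,+}_{j-1}+a^{n,-}_{j+1},\qquad\bar z_j=z_j-D^{n+1}_j,\qquad\text{so that}\qquad a^{n+1}_j=\bar z_j+e^{n+1}_j.\]
All these quantities are uniformly bounded, and $z,\bar z$ are $\cF_n$-measurable. We drop the row index from $e$ and $D$.

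\medskip
\noindent{\bf Sampling.} The first part is
\begin{equation}\label{mart}
Q^{n+1}-B_{n+1}[\bar z,\tilde{\bar z}]=B_{n+1}[e,\tilde{\bar z}]+B_{n+1}[\bar z,\tilde e]+B_{n+1}[e,\tilde e]=h\sum_ic_ie_i+h\sum_j\tilde c_j\tilde e_j.
\end{equation}
Here, with $W_{ij}=W(t_{n+1},x_i,x_j)$,
\begin{align*}
c_i&=4h\sum_j\sgn(j-i)W_{ij}\tilde{\bar z}_j-4h\sum_{j<i}W_{ij}\tilde e_j,\\
\tilde c_j&=4h\sum_i\sgn(j-i)W_{ij}\bar z_i+4h\sum_{i<j}W_{ij}e_i.
\end{align*}
Each product $e_i\tilde e_j$ has been assigned to the later of its two nodes. This is possible because no term with $i=j$ occurs. We use these formulas for all $n<n_*$, and set $c=\tilde c=0$ for $n\geq n_*$. The coefficients are then predictable, uniformly bounded, and zero outside a fixed bounded region. By Lemma \ref{noise}, the sum of \eqref{mart} over $n$ tends to zero.

\medskip
\noindent{\bf Dissipation.} The second part is
\[B_{n+1}[\bar z,\tilde{\bar z}]-B_{n+1}[z,\tilde z]=-B_{n+1}[D,\tilde{\bar z}]-B_{n+1}[z,\tilde D].\]
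A node has at most $\ell/h$ other nodes of its row within distance $\ell$. So this part is bounded by $C\ell h\sum_{|x_j|\leq L}(D_j+\tilde D_j)$, with $C$ and $L$ independent of $h$ and $\ell$. It vanishes when $\vp(t_{n+1},\cdot)\equiv0$. By Lemma \ref{step1}(i), its sum over $n$ is $O(\ell)$, uniformly as $h\to0$.

\medskip
\noindent{\bf Transport.} The third part is $B_{n+1}[z,\tilde z]-Q^n$. Omitting the row index $n$ from $a$ and $b$, we have
\[B_{n+1}[z,\tilde z]=4h^2\sum_{i,j}\ \sum_{\veps,\veps'=\pm1}\sgn(j+\veps'-i-\veps)\,W(t_{n+1},x_i+\veps h,x_j+\veps'h)\,a_i^{\veps}\tilde a_j^{\veps'}.\]
Write $\sgn(j+\veps'-i-\veps)=\sgn(j-i)+\Delta$.

By Taylor's formula, the terms containing $\sgn(j-i)$, minus $Q^n$, equal
\[4\mu h^3\sum_{i,j}\sgn(j-i)\big(W_t\,a_i\tilde a_j+W_x\,b_i\tilde a_j+W_y\,a_i\tilde b_j\big)+O_\ell(h^2),\]
with the derivatives of $W$ evaluated at $(t_n,x_i,x_j)$. Summed over $n$, this equals the corresponding triple integral of the piecewise constant functions, up to $o(1)$. Each product contains a factor $a^h$ or $\tilde a^h$, so Lemma \ref{step1}(ii) applies to it. The limit is
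\begin{equation}\label{P}
P_\ell:=\iiint\sgn(y-x)\Big(W_t\av\eta(x)\av{\tilde\eta}(y)+W_x\av q(x)\av{\tilde\eta}(y)+W_y\av\eta(x)\av{\tilde q}(y)\Big)dx\,dy\,dt,
\end{equation}
where the argument $t$ is suppressed.

Since $j-i$ is even, $\Delta$ is non-zero in only four cases:
\begin{itemize}
\item $\Delta=1$ if $(\veps,\veps')=(-1,1)$ and $j\in\{i,i-2\}$;
\item $\Delta=-1$ if $(\veps,\veps')=(1,-1)$ and $j\in\{i,i+2\}$.
\end{itemize}
In each of them $W=\vp^n_i+O(h)$ for small $h$. So the terms containing $\Delta$ equal
\begin{equation}\label{diag}
4h^2\sum_i\vp^n_i\Big[a_i^-\big(\tilde a_i^++\tilde a_{i-2}^+\big)-a_i^+\big(\tilde a_i^-+\tilde a_{i+2}^-\big)\Big]+O(h^2).
\end{equation}
By uniform continuity, for each $\delta>0$ there is a $C_\delta$ such that
\[|\tilde a^\pm_{i+2}-\tilde a^\pm_i|\leq\delta+C_\delta|U^n_{i+2}-U^n_i|^2.\]
By \eqref{var_jump}, replacing $i\pm2$ by $i$ in \eqref{diag} changes the sum over $n$ by at most $C(\delta+C_\delta V_h)$, where $V_h$ is taken over a fixed large rectangle. As $V_h\to0$ and $\delta$ is arbitrary, this change tends to zero. Also
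\[a^-\tilde a^+-a^+\tilde a^-=\tfrac\mu2\big(a\tilde b-b\tilde a\big).\]
The sum of \eqref{diag} over $n$ is therefore
\[4\mu h^2\sum_{n,i}\vp^n_i\big(a\tilde b-b\tilde a\big)^n_i+o(1)\longrightarrow2\iint\vp\,\av{\eta\tilde q-q\tilde\eta}\,dx\,dt.\]

\medskip
\noindent{\bf Proof of Theorem \ref{cc_thm}:}
Part (a) is contained in Lemma \ref{step1}. For (b), the three parts above add up to $Q^m-Q^0=0$. Hence
\begin{equation}\label{almost}
2\iint\vp\,\av{\eta\tilde q-q\tilde\eta}\,dx\,dt+P_\ell=O(\ell).
\end{equation}
In \eqref{P}, the terms in which the derivative falls on $\vp$ are $O(\ell)$. In the others we substitute $y=x+\ell\xi$. This gives
\[P_\ell=\iiint\vp(t,x)\sgn(\xi)\chi'(\xi)\Big(\av\eta(x)\av{\tilde q}(x+\ell\xi)-\av q(x)\av{\tilde\eta}(x+\ell\xi)\Big)d\xi\,dx\,dt+O(\ell).\]
Translation is continuous in $L^1_{\rm loc}$, and $\int\sgn(\xi)\chi'(\xi)\,d\xi=-2$. Letting $\ell\to0$ in \eqref{almost}, we obtain
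\[\iint\vp\Big(\av{\eta\tilde q-q\tilde\eta}-\av\eta\av{\tilde q}+\av q\av{\tilde\eta}\Big)dx\,dt=0.\]
This holds for all $\vp\in\cT$ supported in $(0,T)\times\RR$. So \eqref{tartar} holds almost everywhere for each of the countably many choices of two pairs from $\cP$. By density it holds, outside a single null set, for all dissipative pairs.\qed

\subsection{Genuinely nonlinear $2\times2$-systems}
DiPerna \cite{dp83a} showed that, for such systems, a bound in the maximum norm implies convergence of viscous approximations and of certain conservative schemes. Theorem \ref{cc_thm} gives the corresponding statement for the Glimm scheme.

\begin{corollary}
Let $d=2$. Suppose that, on an open convex set $\mathcal U$, the system \eqref{claw} is smooth, strictly hyperbolic and genuinely nonlinear, and has global Riemann coordinates and a smooth entropy $\eta_*$ with positive definite Hessian. Let $K'\subset\Pi\subset\mathcal U$, where $\Pi$ is a compact rectangle in the Riemann coordinates. Suppose that each Riemann solution consists of finitely many centered rarefactions and shocks, and that each shock is reached from its left state along a $C^1$ Hugoniot arc in $\Pi$ with $\sigma'\leq0$.

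Then, almost surely, each subsequence of $(U^{h_k})$ with values in $K$ on $[0,T)\times\RR$ has a further subsequence which converges there in $L^1_{\rm loc}$. The limit is a weak solution with data $U_0$ and satisfies the entropy inequality for $\eta_*$.
\end{corollary}
\begin{proof}
Let $\eta$ be a smooth entropy near $\Pi$. For $U,S\in\Pi$ we have $|\eta(U|S)|\leq C|U-S|^2\leq C'\eta_*(U|S)$. By Lemma \ref{lax} and \eqref{D_shocks}, both $\eta_*$ and $\eta+C'\eta_*$ give dissipative pairs. Hence \eqref{tartar} holds for all smooth entropy pairs defined near $\Pi$. By DiPerna's theorem \cite{dp83a} (see also \cite[Chapter XVII]{daf}), a probability measure on $\Pi$ with this property is a Dirac mass. Part (a) of Theorem \ref{cc_thm} identifies the limit.
\end{proof}

\section{Isentropic gas dynamics}
We return to \eqref{mass}--\eqref{mom}, with $U=(\rho,\rho u)$. In these variables the vacuum is the single point $U=0$.

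\subsection{Riemann problems and invariant regions}
Put $\alpha=(\gamma-1)/2$ and $\kappa=\sqrt\gamma/\alpha$. The characteristic speeds are $u\pm\alpha\kappa\rho^\alpha$, and the Riemann invariants are
\[r=u-\kappa\rho^\alpha,\qquad s=u+\kappa\rho^\alpha.\]
For $A>0$ let
\[K_A:=\{\rho>0,\ r\geq-A,\ s\leq A\}\cup\{0\}=\{\rho\geq0,\ |\rho u|\leq A\rho-\kappa\rho^{1+\alpha}\}.\]
This set is compact and convex, and the flux is continuous on it.

We recall the standard solution of the Riemann problem; see \cite{chh,dcl}. For any two states, vacuum included, it consists of a backward and a forward wave, possibly separated by a vacuum. Each wave is a centered rarefaction or a Lax shock, and a shock has positive density on both sides. From left to right, $s$ does not increase across a backward wave, and $r$ does not increase across a forward wave. So a non-vacuum middle state satisfies $s\leq s_l$ and $r\geq r_r$. In a rarefaction both invariants are monotone. It follows that $K_A$ is invariant.

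A shock speed lies between the corresponding characteristic speeds on its two sides. Thus the assumptions of Section \ref{setup} hold with
\[K=K'=K_A,\qquad\Lambda=A\max(1,\alpha),\]
and $n_*=\infty$.

\subsection{Weak entropies}
Let $\lambda=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$. The weak entropy pairs \cite{lpt,cp} are given, for $g\in C^2(\RR)$, by
\begin{align*}
\eta^g&=\rho\int_{-1}^1g(u+z\kappa\rho^\alpha)(1-z^2)^\lambda\,dz,\\
q^g&=\rho\int_{-1}^1(u+\alpha z\kappa\rho^\alpha)\,g(u+z\kappa\rho^\alpha)(1-z^2)^\lambda\,dz.
\end{align*}
They satisfy $\nabla q^g=\nabla\eta^gDf$ for $\rho>0$, and both functions are continuous on $K_A$. Up to constant factors, the choices $g(v)=1,v,v^2$ give mass, momentum and mechanical energy.

\begin{lemma}\label{weak_diss}
If $g\in C^2(\RR)$ is convex, then $(\eta^g,q^g)$ is a dissipative pair on $K_A$.
\end{lemma}
\begin{proof}
The derivatives of $\eta^g$ with respect to the two components of $U$ are
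\[\int_{-1}^1\big(g+(\alpha z\kappa\rho^\alpha-u)g'\big)(1-z^2)^\lambda\,dz\qquad\text{and}\qquad\int_{-1}^1g'\,(1-z^2)^\lambda\,dz,\]
where $g$ and $g'$ are evaluated at $u+z\kappa\rho^\alpha$. They are bounded on the convex set $K_A\setminus\{0\}$. So $\eta^g$ is Lipschitz on $K_A$.

Next, $\eta^g$ is convex on $\{\rho>0\}$, as shown in \cite{lpt}. We recall the reason. Convexity of $\eta^g$ in $U$ is equivalent to convexity of $H=\eta^g/\rho$ in $(\tau,u)$, where $\tau=1/\rho$. With $w(\tau)=\kappa\tau^{-\alpha}$, the formula for $\eta^g$ gives $|H_{\tau u}|\leq|w'|H_{uu}$, and the entropy equation reads $H_{\tau\tau}=(w')^2H_{uu}$. Hence the Hessian of $H$ is non-negative.

Finally, fix a left state $(\rho_-,u_-)$ and parametrize the shock curves by the density $\rho$ on the right. The speeds are
\[\sigma=u_-\mp\Big(\frac\rho{\rho_-}\cdot\frac{\rho^\gamma-\rho_-^\gamma}{\rho-\rho_-}\Big)^{1/2}.\]
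Backward shocks have the upper sign and $\rho>\rho_-$. Forward shocks have the lower sign and $\rho<\rho_-$. The expression in parentheses increases with $\rho$, so in both cases $\sigma$ decreases as $\rho$ moves away from $\rho_-$. By Lemma \ref{lax}, each term in \eqref{D_shocks} is non-negative. The edges of a vacuum region contribute nothing to $D_{\eta^g}$, since $\eta^g$ and $q^g$ are continuous across them.
\end{proof}

We need the following reduction theorem. It is due to DiPerna \cite{dp83b} for a sequence of exponents, to Ding, Chen and Luo and to Chen \cite{dcl,ch} for $1<\gamma\leq\frac53$, to Lions, Perthame and Tadmor \cite{lpt} for $\gamma\geq3$, and to Lions, Perthame and Souganidis \cite{lps} in the remaining range. See also \cite[Sections 6--7]{cp}.

\begin{theorem}\label{reduction}
Let $\gamma>1$. A probability measure on $K_A$ which satisfies \eqref{tartar} for all weak entropy pairs $(\eta^g,q^g)$, $(\eta^{\tilde g},q^{\tilde g})$ with $g,\tilde g\in C_c^2(\RR)$ is a Dirac mass in the variables $(\rho,\rho u)$.
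\end{theorem}

\subsection{Convergence for arbitrary bounded data}
\begin{definition}
A measurable function $U:[0,\infty)\times\RR\to K_A$ is an \emph{entropy solution} of \eqref{mass}--\eqref{mom} with data $U_0$ if
\[\int_0^\infty\!\!\int_\RR\eta^g(U)\vp_t+q^g(U)\vp_x\,dx\,dt+\int_\RR\eta^g(U_0)\vp(0,x)\,dx\geq0\]
for all convex $g\in C^2(\RR)$ and all non-negative $\vp\in C_c^\infty(\RR^2)$.
\end{definition}

The choices $g(v)=\pm1,\pm v$ show that such a function is a weak solution with data $U_0$, and $g(v)=v^2$ gives the energy inequality. We can now state the main result.

\begin{theorem}\label{main}
Let $\gamma>1$, and let $\rho_0\geq0$ and $u_0$ be bounded measurable functions on $\RR$. Choose $A>0$ and $\mu>0$ with
\[|u_0|+\kappa\rho_0^\alpha\leq A,\qquad\mu A\max(1,\alpha)<1.\]
Let $U^h$ be given by the Glimm scheme \eqref{scheme} with the exact Riemann solver, starting from the cell averages of $U_0=(\rho_0,\rho_0u_0)$. Then $U^h$ is defined for all times and has values in $K_A$. Moreover:
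\begin{itemize}
\item[(a)] Let $h_k=2^{-k}$, or let $h_k$ be any sequence satisfying \eqref{mesh}. With probability one, $(U^{h_k})$ is precompact in $L^p_{\rm loc}([0,\infty)\times\RR)$ for $1\leq p<\infty$, and each of its limit points is an entropy solution with data $U_0$.
\item[(b)] In any metric for the topology of $L^1_{\rm loc}([0,\infty)\times\RR)$, the distance from $U^h$ to the set of entropy solutions with data $U_0$ tends to zero in probability as $h\to0$.
\end{itemize}
\end{theorem}
\begin{proof}
The cell averages lie in the convex set $K_A$ and converge to $U_0$ in $L^1_{\rm loc}$. As $K_A$ is invariant, Theorem \ref{cc_thm} applies with $T=\infty$. Fix samples outside its exceptional set.

Any subsequence of $(U^{h_k})$ has a further subsequence which generates a Young measure $\nu$. Each $g\in C_c^2(\RR)$ is the difference of the functions $g(v)+Cv^2$ and $Cv^2$, which are convex for large $C$. By Lemma \ref{weak_diss} and Theorem \ref{cc_thm}(b), $\nu_{t,x}$ satisfies the hypothesis of Theorem \ref{reduction} for almost every $(t,x)$. So $\nu_{t,x}=\delta_{U(t,x)}$ for some function $U$. The subsequence therefore converges to $U$ in $L^1_{\rm loc}$ and, being bounded, in $L^p_{\rm loc}$. By Lemma \ref{weak_diss} and Theorem \ref{cc_thm}(a), $U$ is an entropy solution. This proves (a).

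Every sequence of mesh sizes tending to zero has a subsequence satisfying \eqref{mesh}. By (a), the distance in (b) tends to zero almost surely along that subsequence. This implies (b).
\end{proof}

\section{Final remarks}
Theorem \ref{main} shows that the absence of TVD fields found in \cite{cj} does not prevent the Glimm scheme from converging for large data. It does not settle the two other questions raised there: whether solutions with BV data keep a bounded variation, and whether their density stays positive. Our argument avoids both. As in the corresponding results for the Lax--Friedrichs and Godunov schemes, convergence is up to subsequences. The whole sequence converges whenever the entropy solution is unique.

Independence of the samples within a row is essential to the proof. The later versions of the scheme by Chorin \cite{cho} and Liu \cite{liu} use a single number $\theta^n$ for the whole row, and they are not covered. In fact Theorem \ref{log_thm} is false for them. For a linear transport equation such a scheme shifts the whole row by $\pm h$ in each step, so initial values which alternate between two states keep all their jumps. We do not know whether Theorem \ref{main} holds for these versions.

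Theorem \ref{log_thm} plays the part of the ``weak BV'' estimates for finite volume schemes; see for example \cite{fkmt}. Those come from numerical viscosity, whereas ours uses only conservation in the mean, boundedness and independence. For linear transport the scheme \eqref{scheme} is a voter model, and the decay of the jumps is the familiar clustering of that model \cite{holl}. Theorem \ref{log_thm} shows that a logarithmic form of this clustering holds for every system of conservation laws in one space dimension, as long as the approximations stay bounded.

\end{document}
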